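\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\CL}{\mathcal L}
\newcommand{\CB}{\mathcal B}
\newcommand{\CA}{\mathcal A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Reg}{\mathrm{Reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Entropy formula for semiclassical measures in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We perturb a closed nonpositively curved surface of negative Euler characteristic by a small random smooth conformal factor, leaving its flat part unchanged. Almost surely, every semiclassical measure satisfies Pesin's entropy formula. Away from the flat geodesics it is therefore a multiple of the Liouville measure.

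This follows from an inequality valid in every dimension, for perturbations in any open set of negative curvature. For the empty set it gives the half-entropy bound conjectured by Anantharaman and Nonnenmacher, on every closed nonpositively curved manifold. We also prove the entropy formula on each such manifold for almost every weak potential.
\end{abstract}

\noindent{\bf\small AMSC:} 58J51; 37D25; 37D35; 37D40; 81Q50.

\section{Introduction and statement of results}
\subsection{Background}

Semiclassical measures describe where Laplace eigenfunctions of high frequency live in phase space. Rudnick and Sarnak \cite{RS} conjectured that in negative curvature the Liouville measure is the only one. Lindenstrauss \cite{L} proved this for Hecke eigenfunctions on compact arithmetic surfaces.

In nonpositive curvature there is an obstruction. A flat cylinder carries very accurate quasimodes \cite{Do}, and true eigenfunctions can fail to equidistribute on manifolds containing one \cite{H}. The problem becomes the following: on a nonpositively curved surface, is concentration on flat geodesics the \emph{only} way in which equidistribution can fail?

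The main general constraints involve entropy. For Anosov flows, Anantharaman \cite{A} proved that it is positive. Explicit bounds were obtained in \cite{AN,AKN}, together with the conjecture that the entropy is at least half the sum of the positive Lyapunov exponents. Rivi\`ere proved this for Anosov surfaces \cite{R1} and for nonpositively curved surfaces \cite{R2}. The latter is the closest earlier result. On Anosov surfaces, semiclassical measures also have full support \cite{DJN}. None of these results forbids a positive mass on a hyperbolic closed geodesic.

Small perturbations are known to improve the equidistribution of time-evolved states \cite{ER,IV}. Equidistribution of all eigenfunctions was obtained in \cite{CG} for random perturbations of the Laplacian which are not differential operators.

\bigskip
We answer the above question for almost every metric in a smooth random family with a prescribed flat part. The flow need not be uniformly hyperbolic, and some geodesics may never see the perturbation. Our main inequality counts the entropy of these geodesics twice and the entropy of the others once.

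Several ingredients come from earlier work. The parametrix on the universal cover is in the tradition of \cite{Be}. Damped propagators were estimated by pressures in \cite{NZ,S}. Discarding pairs of orbits with unrelated phases is Berry's diagonal approximation \cite{By}; see \cite{FW,G} for transfer operators. Our use of the three lines theorem resembles the interpolation proof of the entropic uncertainty principle \cite{MU}, on which \cite{AN} relies.

\subsection{Settings}

Throughout, $(M,g_0)$ is a closed connected smooth Riemannian manifold of dimension $d\ge2$ and nonpositive sectional curvature. Vectors and covectors are identified by the metric under consideration, and $SM$ is its unit bundle.

For a finite measure $\nu$ invariant under the geodesic flow, $h(\nu)$ is its entropy and $\lambda^+(\nu)$ is the integral of the sum of the positive Lyapunov exponents. Both are homogeneous of degree one in $\nu$. Ruelle's inequality reads $h(\nu)\le\lambda^+(\nu)$, and equality is \emph{Pesin's formula}.

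\begin{definition}\label{def-sc}
Let $P_j=-\hbar_j^2\Delta_g$ with $\hbar_j\to0$, and let $\psi_j$ be smooth functions with
$$\|\psi_j\|_{L^2}=1,\qquad \|(P_j-1)\psi_j\|_{L^2}=o(\hbar_j/|\log\hbar_j|).$$
If $\langle \mathrm{Op}_{\hbar_j}(b)\psi_j,\psi_j\rangle\to\mu(b)$ for all $b\in C_c^\infty(T^*M)$, we call $\mu$ a semiclassical measure of $g$. We use the same definition for $P_j=-\hbar_j^2\Delta_g+\tau_jV$, where $V$ is smooth and real and $\tau_j\to0$.
\end{definition}

Such a $\mu$ is an invariant probability on $SM$ (see \cite{Z}). The definition includes the limits of all sequences of eigenfunctions.

\paragraph{The perturbation.} Let $O\subset M$ be an open set, possibly empty, on which all sectional curvatures are negative. It is exhausted by the compact sets
$$O_k=\{x\in O:\ \mathrm{dist}(x,M\setminus O)\ge 1/k,\ \text{all curvatures at $x$ are }\le-1/k\}.$$
Fix a smooth $\beta:\mathbb R\to[0,1]$, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. For each $k$ choose a maximal $2^{-k}$-separated subset of $M$. Let $I_k$ consist of those of its points $z$ for which $\overline B(z,3\cdot2^{-k})\subset O_k$. Set $\beta_{k,z}(x)=\beta(2^k\mathrm{dist}(x,z))$ and
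\begin{equation}\label{eq-V}
V_\omega=\sum_{k\ge k_0}e^{-k^2}\sum_{z\in I_k}\omega_{k,z}\,\beta_{k,z},\qquad g_\omega=(1+V_\omega)g_0 .
\end{equation}
The $\omega_{k,z}$ are independent and uniform in $[-1,1]$, with joint law $\PP$.

The bumps of a given level have bounded overlap. Hence the $V_\omega$ form a compact subset of $C^\infty(M)$, which shrinks to $0$ as $k_0\to\infty$. They vanish to infinite order outside $O$. If $x\in O$ and $k\ge k_0$ is the first index with $x\in O_k$, the $2$-jet of $V_\omega$ at $x$ is at most $C4^ke^{-k^2}$, which is much smaller than $1/k$. We can thus fix $k_0$ so large that $|V_\omega|\le\frac12$ and every $g_\omega$ is nonpositively curved on $M$ and negatively curved on $O$.

Let $K\subset SM$ be the compact invariant set of vectors whose geodesic never meets $O$. It does not depend on $\omega$.

\medskip\noindent
{\bf Theorem A.} {\it For almost every $\omega$, every semiclassical measure $\mu$ of $g_\omega$ satisfies}
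\begin{equation}\label{eq-main}
h(\mu)+h(\mu|_K)\ge\lambda^+(\mu).
\end{equation}

\noindent
{\bf Corollary B.} {\it
\begin{enumerate}
\item Suppose that $K$ is empty or has zero topological entropy. For almost every $\omega$, every semiclassical measure of $g_\omega$ satisfies $h(\mu)=\lambda^+(\mu)$.
\item On every closed manifold of nonpositive curvature, with no perturbation, every semiclassical measure satisfies $h(\mu)\ge\frac12\lambda^+(\mu)$.
\end{enumerate}}

Let $\Reg\subset SM$ be the open invariant set of vectors whose geodesic has no nonzero perpendicular parallel Jacobi field. The manifold has \emph{rank one} if $\Reg\ne\emptyset$. We then write $m_{\Reg}$ for the normalized Liouville measure on $\Reg$. On a surface, the complement of $\Reg$ consists of the \emph{flat geodesics}, along which the curvature vanishes identically.

\medskip\noindent
{\bf Theorem C.} {\it Let $M$ be a surface of negative Euler characteristic and let $O$ be the set where the curvature of $g_0$ is negative. For almost every $\omega$, every semiclassical measure of $g_\omega$ has the form
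$$\mu=t\,m_{\Reg}+\mu_{\mathrm{flat}},\qquad 0\le t\le1,$$
where $\mu_{\mathrm{flat}}$ is carried by the flat geodesics. In particular, no semiclassical measure charges a hyperbolic closed geodesic.}

\medskip
The term $\mu_{\mathrm{flat}}$ cannot be removed in general (see Appendix \ref{app}).

In higher dimension there may be no point at which all curvatures are negative. The last result covers these manifolds too, by adding a weak potential and keeping the metric. Here $V_\omega$ is defined by \eqref{eq-V} with $O=O_k=M$.

\medskip\noindent
{\bf Theorem D.} {\it For almost every $\omega$ the following holds. Let $\delta>0$, $\hbar_j\to0$ and $\hbar_j^{1-\delta}\le\tau_j\le\hbar_j^{1/2+\delta}$. Every semiclassical measure $\mu$ of $-\hbar_j^2\Delta_{g_0}+\tau_jV_\omega$ satisfies $h(\mu)=\lambda^+(\mu)$. If $g_0$ has rank one, then $\mu|_{\Reg}$ is a multiple of $m_{\Reg}$.}

\subsection{Plan of the paper}

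In Section \ref{sec-count} we start from a measure violating \eqref{eq-main} and construct an observable $a$. We then bound a weighted count of the pairs of geodesic segments which the perturbation cannot tell apart.

In Section \ref{sec-wkb} we construct a Schr\"odinger parametrix weighted by $\exp(\theta\int a)$, for complex $\theta$ and up to any multiple of $|\log\hbar|$.

In Section \ref{sec-A} we bound it for $\Re\theta=1$ by a second moment, and for $\Re\theta=0$ by conservation of the norm. Interpolation gives Theorem A and Corollary B.

Theorems C and D are proved in Section \ref{sec-CD}. Appendix \ref{app} discusses the part of $\mu$ carried by $K$.

\section{Counting geodesic segments}\label{sec-count}

In this section $g$ is a fixed nonpositively curved metric. The curvature assumption on $O$ is not used, so $O=M$ is allowed.

\subsection{Two weights}

We use the following classical facts.

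\begin{description}
\item[(F1)] Entropy is upper semicontinuous on invariant probabilities \cite{N}. Consequently, let $X\subset SM$ be compact and invariant, $\mu$ an invariant probability on $X$, and $\eps>0$. There is $f\in C(X)$ such that $\mu(f)<h(\mu)+\eps$ and $h(\nu)\le\nu(f)$ for every invariant $\nu$ on $X$ \cite[Theorem 9.12]{W}.

\item[(F2)] Let $X\subset SM$ be closed, $f$ continuous and $\rho>0$. Suppose that $h(\nu)-\nu(f)<b$ for every invariant probability carried by $X$. For $L$ large, every $(L,\rho)$-separated set $E$ whose orbits stay in $X$ during $[0,L]$ satisfies $\sum_{E}\exp(-\int_0^Lf)\le e^{bL}$. This is Misiurewicz's argument for the variational principle \cite[proof of Theorem 9.10]{W}.

\item[(F3)] Let $\varphi(v)\ge0$ be the trace of the second fundamental form of the unstable horosphere of $v$. Then $\varphi$ is continuous, and $\nu(\varphi)=\lambda^+(\nu)$ for every invariant $\nu$. If $r$ is the distance to a point of the universal cover, then $\Delta r\ge\varphi(\nabla r)$. See \cite{Ba,FM}.
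\end{description}

\begin{lemma}\label{lem-weights}
Let $\mu$ be an invariant probability violating \eqref{eq-main}. There are continuous functions $f_1$ and $f_0\ge0$ on $SM$ such that $\mu(\varphi-f_1-f_0)>0$ and, for invariant $\nu$,
$$h(\nu)\le\nu(f_1)\ \text{ always},\qquad h(\nu)\le\nu(f_0)\ \text{ if $\nu$ is carried by }K.$$
\end{lemma}

\begin{proof}
Let $\eps>0$. By (F1) we get $f_1$ with $\mu(f_1)<h(\mu)+\eps$. We also get $f\in C(K)$ which dominates entropy on $K$ and satisfies $\int_Kf\,d\mu<h(\mu|_K)+\eps$. If $\mu(K)=0$, a large constant will do.

All invariant integrals of $f$ are nonnegative, so a long time average of $f$ is at least $-\eps$. Add $\eps$ to this average and extend it to a nonnegative continuous function on $SM$. Multiplying by a cutoff equal to $1$ on $K$ and supported close enough to $K$, we obtain $f_0$ with $\mu(f_0)<h(\mu|_K)+3\eps$. For $\eps$ small, (F3) gives the conclusion.
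\end{proof}

\subsection{Subordinate segments}

For $x,y\in M$ and $T\ge10$, let $\CS_T(x,y)$ be the set of unit speed geodesic segments $\sigma$ from $y$ to $x$ whose length $|\sigma|$ lies in $(T/2,2T)$. It has at most $e^{CT}$ elements.

Let $\rho<1$ be less than a tenth of the injectivity radius. The segments with length in $[L,L+\rho]$ are $(L,\rho)$-separated. Indeed, if two of them stay $\rho$-close during $[0,L]$, so do their lifts from a common point. The endpoints are then lifts of $x$ at distance at most $3\rho$. They coincide, and so do the segments. Thus $\CS_T(x,y)$ is a union of $O(T)$ separated sets, which we call \emph{length classes}.

\begin{definition}
Fix a compact set $Y\subset O$ and an integer $p\ge3$. For $\sigma,\sigma'\in\CS_T(x,y)$, we write $\sigma'\prec\sigma$ if every point $\sigma'(s)\in Y$ with $s\ge3$ is at $g_0$-distance less than $T^{-p}$ from the image of $\sigma$. We write $\sigma\sim\sigma'$ if $\sigma'\prec\sigma$ and $\sigma\prec\sigma'$.
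\end{definition}

\begin{lemma}\label{lem-sub}
Let $f_0$ be as in Lemma \ref{lem-weights} and let $\eps>0$. There are $Y=O_j$, $p$ and $C$ such that, for all $x,y,T$ and $\sigma\in\CS_T(x,y)$,
$$\sum_{\sigma'\prec\sigma}e^{-\int_{\sigma'}f_0}\le Ce^{\eps T}.$$
\end{lemma}

\begin{proof}
It is enough to consider large $T$. Decrease $\rho$ so that $f_0$ varies by at most $\eps/20$ on balls of radius $\rho$.

There is an open set $Y_0$, relatively compact in $O$, such that $h(\nu)-\nu(f_0)<\eps/20$ for all invariant probabilities giving no mass to the vectors based in $Y_0$. Otherwise, exhausting $O$ and using upper semicontinuity, we would find a measure on $K$ with $h(\nu)>\nu(f_0)$. Choose $\rho_1\le\rho$ and $Y=O_j$ containing the closed $\rho_1$-neighborhood of $Y_0$.

Let $\Lambda>0$ be such that the time-$t$ map of the flow is $Ce^{\Lambda|t|}$-Lipschitz. Choose $p\ge2+10\Lambda/\eps$ and set $m=(p-2)\Lambda^{-1}\log T$. Then $T\le e^{\eps m/10}$.

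Fix a length class $[L,L+\rho]$ and cut $[3,L-1]$ into blocks of length $m$ and a shorter remainder. To each block of each $\sigma'\prec\sigma$ in this class we attach a \emph{label}: an orbit segment which stays $\rho/2$-close to $\dot\sigma'$ on that block.

\emph{Blocks avoiding $Y_0$.} We take the label in a maximal $(m,\rho/2)$-separated set of orbit segments avoiding $Y_0$. By (F2), the weights $\exp(-\int f_0)$ of these labels add up to at most $e^{\eps m/20}$. The weight of the block is at most $e^{\eps m/20}$ times that of its label.

\emph{Blocks meeting $Y_0$.} Suppose $\sigma'(s)\in Y_0$. Cut $\sigma$ into $N=O(T)$ arcs of length at most $\rho$, and mark $N+1$ equally spaced points on $\sigma'([s,s+\rho_1])\subset Y$. Two of them are $O(T^{-p})$-close to the same arc of $\sigma$, and their mutual distance is at least $\rho_1/N$. Moving the endpoints of a short geodesic of length $l$ by $e\ll l$ changes its direction by $O(e/l)$. Hence there are $s_1\in[s,s+\rho_1]$ and $s_2$ such that $\dot\sigma'(s_1)$ is $O(T^{1-p})$-close to $\pm\dot\sigma(s_2)$.

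On the whole block, $\dot\sigma'$ therefore stays within $O(T^{1-p}e^{\Lambda m})=O(1/T)$ of a piece of the complete geodesic extending $\sigma$, run in one of the two directions. This piece starts at a time of size $O(T)$. Rounding that time to a fixed fine mesh, we need only $O(T)$ labels. The weight of the block is at most $1$, since $f_0\ge0$.

The times of $[0,L]$ outside the blocks form two intervals of total length at most $m+4$. They require $Ce^{Cm}=T^{O(1)}$ labels. By separation, $\sigma'$ is determined by its length class and its labels. There are at most $2T/m$ blocks, so the sum is at most
$$T^{O(1)}\bigl(e^{\eps m/10}+CT\bigr)^{2T/m}\le T^{O(1)}(1+C)^{2T/m}e^{\eps T/5}.$$
Since $m\to\infty$ with $T$, the lemma follows.
\end{proof}

Fix a countable set $\CA$ of smooth real functions on $T^*M$, polynomial in the fibers, which is uniformly dense in the continuous functions on $\{|\xi|_{g_0}\le2\}$. For $a\in\CA$ put
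$$W(\sigma)=\exp\Bigl(\int_\sigma a-\frac12\int_1^{|\sigma|}\Delta r\,ds\Bigr).$$
The last integral is taken along a lift of $\sigma$, and $r$ is the distance to its origin.

\begin{proposition}\label{prop-count}
Let $g$ be one of the $g_\omega$, and let $\mu$ be an invariant probability violating \eqref{eq-main}. There is $a\in\CA$ with $\mu(a)>0$ and the following property. For each $\eps>0$ there are $Y=O_j$ and integers $p,n$ such that
\begin{equation}\label{eq-H}
\sum_{\substack{\sigma,\sigma'\in\CS_T(x,y)\\ \sigma\sim\sigma'}}W(\sigma)W(\sigma')\le ne^{\eps T}\qquad\text{for all }x,y\in M,\ T\ge10 .
\end{equation}
The same holds for $g=g_0$ and $O=M$.
\end{proposition}

\begin{proof}
Choose $a\in\CA$ with $\mu(a)>0$ and $2a\le\varphi-f_1-f_0$ on $SM$. By (F3), $W(\sigma)\le C\exp(-\frac12\int_\sigma(f_1+f_0))$. Hence
$$W(\sigma)W(\sigma')\le C\Bigl(e^{-\int_\sigma f_1-\int_{\sigma'}f_0}+e^{-\int_{\sigma'}f_1-\int_\sigma f_0}\Bigr).$$
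Since $\sim$ is symmetric, the left side of \eqref{eq-H} is at most
$$2C\sum_\sigma e^{-\int_\sigma f_1}\sum_{\sigma'\prec\sigma}e^{-\int_{\sigma'}f_0}.$$
By Lemma \ref{lem-sub} we can make the inner sum $O(e^{\eps T/2})$. The remaining sum is $O(e^{\eps T/2})$, by (F2) applied to each length class.
\end{proof}

\section{A weighted parametrix}\label{sec-wkb}

Here $g$ ranges over a $C^\infty$-compact set of nonpositively curved metrics, and all estimates are uniform in $g$.

\subsection{Polynomial bounds along rays}

Fix a point $y$ of the universal cover and let $r$ be the distance to $y$. The function
$$S(t,x)=\frac{r^2}{2t}+\frac t2$$
solves $\partial_tS+\frac12|\nabla S|^2=\frac12$. Set $X=\nabla S$ and $D=\partial_t+\nabla_X$. Thus $D$ is the covariant derivative along the rays $t\mapsto\exp_y(tv)$.

We work in the region $1\le t\le T$, $t/2\le r\le2t$, which is a union of rays. A tensor field $F$ on it is \emph{tame} if its spatial derivatives satisfy $|\nabla^jF|\le C_jT^{C_j}$ for every $j\ge0$, uniformly in $y$ and $T\ge10$.

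\begin{lemma}\label{lem-tame}
The field $X$ is tame. If $F$ is a function such that $DF$ and $F|_{t=1}$ are tame, then $F$ is tame.
\end{lemma}

\begin{proof}
Let $U=\nabla X=\mathrm{Hess}(r^2)/2t$. By Hessian comparison, $0\le U\le C$ in our region. For any tensor field $F$,
\begin{equation}\label{eq-comm}
(D\nabla F)(Z)=\nabla_ZDF-\nabla_{UZ}F+R(X,Z)\cdot F,
\end{equation}
where $R$ is the curvature. As $DX=0$, this gives the Riccati equation $DU=-U^2-R(\cdot,X)X$. Applying \eqref{eq-comm} $j\ge1$ times, we get
$$D\nabla^jU=-U^\sharp\nabla^jU+E_j .$$
Here $U^\sharp$ is the sum of the actions of $U$ on the $j+2$ indices, and $E_j$ is a polynomial in $X,U,\dots,\nabla^{j-1}U$ and the derivatives of $R$.

The operator $U^\sharp$ is symmetric and nonnegative, so $D|\nabla^jU|\le|E_j|$. At $t=1$ all derivatives are bounded. Integration along rays and induction on $j$ show that $U$, hence $X$, is tame.

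In the same way, $D\nabla^jF=-U^\sharp\nabla^jF+\nabla^jDF+E_j'$, where $E_j'$ is linear in the lower derivatives of $F$, with tame coefficients. The same induction applies.
\end{proof}

\subsection{Construction}

Fix $a\in\CA$ and a semiclassical differential operator $A_0$ with principal symbol $a$, of order at most $q$, where $q\ge2$. Let $A$ be its symmetric part in $L^2(g)$. Fix $\delta,\kappa\in(0,\frac14]$ and $N_0,R_0\ge1$, and set $T=N_0|\log\hbar|$.

Let $w=w_0+\sum_{z\in I}\zeta_zw_z$ be a real potential, affine in $\zeta\in[-2,2]^I$. The finite set $I$ and the functions $w_0,w_z$ may depend on $\hbar$. We assume that, uniformly in $\zeta$,
\begin{equation}\label{eq-w}
|\nabla^jw|\le C_j\hbar^{1/2+\delta}T^{C_j}\qquad(j\ge0).
\end{equation}
Set
$$H=\tfrac12(-\hbar^2\Delta_g-1)+w,\qquad \CL_\theta=\partial_t+\frac i\hbar H-\theta A .$$
Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ near $1$ and supported in $(1-\kappa,1+\kappa)$.

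\begin{proposition}\label{prop-wkb}
There are operators $\CU_\theta(t)$ on $L^2(g)$, $1\le t\le T$, with smooth kernels which are entire in $\theta$, such that the following holds for $\hbar$ small, $|\Re\theta|\le2$ and $|\Im\theta|\le R_0+1$.
\begin{enumerate}
\item $B=\CU_\theta(1)$ does not depend on $\theta$ or $w$, and $BB^*=\chi(\hbar\sqrt{-\Delta_g})^2+O(\hbar)$.
\item $\|\CL_\theta\,\CU_\theta(t)\|\le\hbar$.
\item The kernel of $\CU_\theta(T)$ is
\begin{equation}\label{eq-kernel}
(2\pi\hbar)^{-d/2}\sum_{\sigma\in\CS_T(x,y)}e_\sigma\,c_\sigma(\zeta)\exp\Bigl(-\frac i\hbar\int_1^Tw\bigl(\sigma(t|\sigma|/T)\bigr)dt\Bigr).
\end{equation}
Here $c_\sigma$ is a polynomial in $\zeta$, of degree bounded independently of $\hbar$, with $|c_\sigma|\le2$. The factor $e_\sigma$ does not depend on $\zeta$, and $|e_\sigma|\le e^{CT}$. If $|\Re\theta-1|\le\kappa$, then $|e_\sigma|\le Ce^{C\kappa T}W(\sigma)$.
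\end{enumerate}
The constant $C$ does not depend on $\kappa$, $N_0$ or $R_0$.
\end{proposition}

\begin{proof}
Lift everything to the universal cover. By Lemma \ref{lem-tame},
$$e^{-iS/\hbar}Ae^{iS/\hbar}=a(x,dS)+A',\qquad A'=\hbar\, b_0+\sum_{j=1}^q\hbar^j\,b_j\cdot\nabla^j,$$
with tame coefficients $b_j$. Define $\Phi$ by
$$D\Phi=-\tfrac12\Delta S+\theta\,a(x,dS)-\frac i\hbar w,\qquad\Phi|_{t=1}=0 .$$
By \eqref{eq-w} and Lemma \ref{lem-tame}, $\hbar^{1/2-\delta}\Phi$ is tame. Using the equation for $S$, we find
$$\CL_\theta\bigl(e^{iS/\hbar+\Phi}c\bigr)=e^{iS/\hbar+\Phi}(Dc-Qc),\qquad Q=e^{-\Phi}\Bigl(\frac{i\hbar}2\Delta+\theta A'\Bigr)e^{\Phi}.$$
Each derivative falling on $e^\Phi$ costs $\hbar^{\delta-1/2}$ times a tame factor. Hence $\hbar^{-2\delta}Q$ has tame coefficients. They are polynomials in $(\theta,\zeta)$.

Let $\Theta(x,y)\ge1$ be the Jacobian of $\exp_x$ at $\exp_x^{-1}y$. Solve
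$$Dc_0=0,\quad c_0|_{t=1}=\chi(r)\Theta^{-1/2},\qquad Dc_{j+1}=Qc_j,\quad c_{j+1}|_{t=1}=0 .$$
By Lemma \ref{lem-tame}, $\hbar^{-2\delta j}c_j$ is tame. Since $Q$ is a differential operator, $c_j$ is supported on the rays with $|v|\in\operatorname{supp}\chi$. Put $c=\sum_{j<N}c_j$, so that $|c|\le2$ for $\hbar$ small. We define the kernel of $\CU_\theta(t)$ by summing $(2\pi\hbar)^{-d/2}e^{iS/\hbar+\Phi}c$ over the lifts of $x$.

There are at most $e^{CT}$ nonzero terms, and $|e^\Phi|\le e^{CT}$ because $w$ is real. Moreover $Dc-Qc=-Qc_{N-1}=O(\hbar^{2\delta N}T^{C_N})$. As $e^{CT}$ is a fixed power of $\hbar^{-1}$, a large fixed $N$ gives (2).

Integrating the equation for $\Phi$ gives \eqref{eq-kernel}. We take $e_\sigma=0$ unless the speed $|v|=|\sigma|/T$ belongs to $\operatorname{supp}\chi$. In that case
$$\log|e_\sigma|=\int_1^T\bigl(\Re\theta\;a(x,dS)-\tfrac12\Delta S\bigr)dt,$$
the integral being taken along the ray. Now $\Delta S=(1+r\Delta r)/t\ge|v|\Delta r$ and $\bigl||v|-1\bigr|\le\kappa$. Passing to arc length gives (3).

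Finally, on the cover the kernel of $BB^*$ at $(x,x')$ is an integral in $y$ with phase $\frac12(\mathrm{dist}(x,y)^2-\mathrm{dist}(x',y)^2)$. Its gradient in $y$ is $\exp_y^{-1}x'-\exp_y^{-1}x$, so the kernel is $O(\hbar^\infty)$ away from the diagonal. Near the diagonal, write the phase in coordinates as $(x-x')\cdot\xi(x,x',y)$, with $\xi(x,x,y)=-\exp_x^{-1}y$. Take $\xi$ as the variable of integration; on the diagonal, $dy=\Theta\,d\xi$. This shows that $BB^*$ is a pseudodifferential operator with principal symbol $\chi(|\xi|)^2$, and (1) follows from the functional calculus \cite{Z}.
\end{proof}

\section{Proofs of Theorem A and Corollary B}\label{sec-A}

\subsection{A lemma on holomorphic functions}

\begin{lemma}\label{lem-three}
Let $0<b<b'\le C_2$. There are $R_0,T_0\ge1$ and $\eta_0>0$ such that, for $T\ge T_0$, no entire function $F$ has all the following properties on the rectangle $|\Re\theta|\le1$, $|\Im\theta|\le R_0$:
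\begin{enumerate}
\item[(i)] $|F|\le e^{C_2T}$;
\item[(ii)] $|F|\le1+\eta_0$ for $\Re\theta=0$;
\item[(iii)] $|F|\le e^{bT}$ for $\Re\theta=1$;
\item[(iv)] for some $s\in[b',C_2]$ and all $y\in[-1,1]$,
$$|F(iy/T)-1-isy|\le\eta_0+C_2y^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=(b'-b)/2$ and choose $R_0$ with $\gamma R_0^2\ge C_2+\gamma$. If $F$ has these properties, then $G(\theta)=F(\theta)e^{\gamma T\theta^2}$ has modulus at most $1$ on the horizontal sides. The maximum principle on each half of the rectangle gives
$$|G(\theta)|\le(1+\eta_0)\begin{cases}e^{(b+\gamma)T\Re\theta}&\text{if }\Re\theta\ge0,\\ e^{(C_2+\gamma)T|\Re\theta|}&\text{if }\Re\theta\le0.\end{cases}$$

Suppose that such functions exist along a sequence with $T\to\infty$ and $\eta_0\to0$. The functions $z\mapsto G(z/T)$ are locally bounded, so a subsequence converges to an entire function $G_\infty$. By (iv), $G_\infty(0)=1$, and $G_\infty'(0)$ is real and at least $b'$. But $|G_\infty(x)|\le e^{(b+\gamma)x}$ for $x>0$. This forces $G_\infty'(0)\le b+\gamma<b'$, a contradiction.
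\end{proof}

\subsection{The key estimate}

We treat two cases together.
\begin{itemize}
\item In the \emph{metric case}, $P_\omega=-\hbar^2\Delta_{g_\omega}$, and we set $\tau=1$ and $\delta=\frac14$.
\item In the \emph{potential case}, $P_\omega=-\hbar^2\Delta_{g_0}+\tau V_\omega$, where $\hbar^{1-\delta}\le\tau\le\hbar^{1/2+\delta}$ and $0<\delta\le\frac14$. Here $O=M$, and the metric attached to every $\omega$ is $g_0$.
\end{itemize}

Fix $\delta$, $a\in\CA$, $c\in(0,1)$, $C_1$, $Y$, $p$ and $n$. Put
$$\eps=c/5,\qquad T=(d+7)\eps^{-1}|\log\hbar| .$$
Let $\Omega_*$ be the set of $\omega$ whose metric satisfies \eqref{eq-H}. It is closed, because segments depend continuously on the metric and the conditions defining the sum are open. For $\eta>0$, let $\CB(\hbar,\tau)$ be the open set of $\omega$ for which some smooth $\psi$ satisfies
\begin{equation}\label{eq-bad}
\|\psi\|=1,\quad\|\psi\|_{H^q_\hbar}<C_1,\quad\|(P_\omega-1)\psi\|<\frac{\eta\hbar}T,\quad\Re\langle A_0\psi,\psi\rangle>c .
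\end{equation}
Here $H^q_\hbar$ is the semiclassical Sobolev space.

\begin{proposition}\label{prop-key}
There is $\eta>0$ such that $\PP(\Omega_*\cap\CB(\hbar,\tau))\le\hbar^6$ for all small $\hbar$ and all allowed $\tau$.
\end{proposition}

\begin{proof}
Let $C_2$ be large in terms of $A_0$, $C_1$ and the constant $C$ of Proposition \ref{prop-wkb}. Lemma \ref{lem-three}, with $b=2\eps$ and $b'=c/2$, provides $R_0$ and $\eta_0$. Choose $\kappa\le\frac14$ with $2C\kappa\le\eps$.

\medskip\noindent\emph{Step 1: freezing the metric.}
Choose $k$ with $T^{-p}/8<2^{-k}\le T^{-p}/4$, and let $I=I_k$. Then $|I|=O(T^{dp})$ and $e^{-k^2}=\hbar^{o(1)}$. Fix all coordinates of $\omega$ of level different from $k$. Cut $[-1,1]^I$ into cubes of side $\ell$, where
$$\tfrac12\hbar^{1-\delta/2}\le\ell':=\tau e^{-k^2}\ell\le\hbar^{1-\delta/2}.$$
This is possible since $\tau\ge\hbar^{1-\delta}$. By Fubini's theorem, it suffices to show that $\CB(\hbar,\tau)$ has relative measure at most $\hbar^6$ in each cube which meets $\Omega_*$. If $I$ is empty, the cube is a point of mass one.

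Pick $\omega^0\in\Omega_*$ in such a cube, and let $g$ be its metric. Parametrize the cube by $\zeta=(\omega-\omega^0)/\ell$, which ranges over a unit cube $Z\subset[-1,1]^I$. Define $w$ by
\begin{align*}
w_0&=0,& w_z&=-\frac{\ell'\beta_{k,z}}{2(1+V_{\omega^0})}&&\text{in the metric case},\\
w_0&=\tfrac12\tau V_{\omega^0},& w_z&=\tfrac12\ell'\beta_{k,z}&&\text{in the potential case}.
\end{align*}
Then \eqref{eq-w} holds. In the potential case, $2H=P_\omega-1$. In the metric case $g_\omega=(1-2w)g$, so
$$2H=(1-2w)(P_\omega-1)+\tfrac{d-2}2\,\hbar^2\,\nabla\log(1-2w)\cdot\nabla .$$
The last term is $O(\hbar^{3/2})$ from $H^1_\hbar$ to $L^2$, and the ratio of the two volume forms tends to $1$.

Suppose that $\psi$ satisfies \eqref{eq-bad}, and normalize it in $L^2(g)$. In both cases, for $\hbar$ small,
\begin{equation}\label{eq-psi}
\|H\psi\|\le\frac{\eta\hbar}T,\qquad\|A\psi\|^2\le C_2,\qquad s:=\langle A\psi,\psi\rangle\in[c/2,C_2].
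\end{equation}

\medskip\noindent\emph{Step 2: the second moment.}
Majorize the indicator of $Z$ by a product $\varrho(\zeta)=\prod_z\varrho_z(\zeta_z)$. Each $\varrho_z$ is smooth, takes values in $[0,1]$, is supported within $1/|I|$ of the corresponding side of $Z$, and has $j$-th derivative $O(|I|^j)$. The integral of $\varrho$, and of any partial product, is at most $e^2$.

Let $|\Re\theta-1|\le\kappa$ and $|\Im\theta|\le R_0+1$. Expand the squared modulus of \eqref{eq-kernel} and integrate it against $\varrho$.

Consider a pair with $\sigma'\not\prec\sigma$. Some point $\sigma'(s')\in Y$, with $s'\ge3$, is at distance at least $4\cdot2^{-k}$ from $\sigma$. For $\hbar$ small, this point is within $2^{-k}$ of some $z\in I$. Then $w_z$ vanishes along $\sigma$. On the other hand, $w_z$ has constant sign, and $|w_z|\ge\ell'/3$ on an arc of $\sigma'([2,|\sigma'|])$ of length comparable to $2^{-k}$. The phase of this pair is therefore affine in $\zeta_z$, with slope at least a constant times $\hbar^{-\delta/2}T^{-p}$ in absolute value.

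The factor $c_\sigma\overline{c_{\sigma'}}$ is a bounded polynomial of bounded degree in $\zeta_z\in[-2,2]$, so its derivatives are bounded. Each integration by parts in $\zeta_z$ thus gains $O(\hbar^{\delta/2}T^{p+dp})$, and the pair contributes $O(\hbar^\infty)$. The case $\sigma\not\prec\sigma'$ is symmetric. The number of pairs is at most a fixed power of $\hbar^{-1}$, so all these pairs together are negligible.

The remaining pairs satisfy $\sigma\sim\sigma'$. By \eqref{eq-H} and Proposition \ref{prop-wkb}(3), integration in $x$ and $y$ gives the Hilbert--Schmidt bound
$$\int_Z\|\CU_\theta(T)\|_{HS}^2\,d\zeta=O(\hbar^{-d}e^{2\eps T}).$$
Integrate this over the above rectangle of values of $\theta$. Then apply Markov's inequality in $\zeta$ and the mean value inequality in $\theta$. Since $e^{\eps T}=\hbar^{-d-7}$, we find that for $\hbar$ small, outside a set of $\zeta\in Z$ of measure at most $\hbar^6$,
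\begin{equation}\label{eq-good}
\|\CU_\theta(T)\|^2\le e^{3\eps T}\qquad\text{for }\Re\theta=1,\ |\Im\theta|\le R_0 .
\end{equation}

\medskip\noindent\emph{Step 3: interpolation.}
It remains to show that \eqref{eq-psi} and \eqref{eq-good} are incompatible. Assume both, and set
$$u(t)=\CU_\theta(t)B^*\psi,\qquad F(\theta)=\langle u(T),\psi\rangle .$$
Since $(-\hbar^2\Delta_g-1)\psi=o(1)$, Proposition \ref{prop-wkb}(1) gives $u(1)=\psi+o(1)$ and $\|B^*\psi\|\le1+o(1)$. The function $F$ is entire. We check the properties of Lemma \ref{lem-three}, with $T-1$ in place of $T$. Property (i) follows from \eqref{eq-kernel} and $T\ge|\log\hbar|$. Property (iii) follows from \eqref{eq-good}.

Let $\theta$ be imaginary. Then $\frac i\hbar H-\theta A$ is skew-symmetric on smooth functions. We have $\CL_\theta u=O(\hbar)$ and $\CL_\theta\psi=\frac i\hbar H\psi-\theta A\psi$. The energy inequality, applied to $u$ and to $u-\psi$, gives
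$$\|u(t)\|\le1+o(1),\qquad\|u(t)-\psi\|\le\eta+o(1)+|\theta|(T-1)\|A\psi\| .$$
The first bound is (ii). Moreover,
$$\frac d{dt}\langle u,\psi\rangle=\theta s+\theta\langle u-\psi,A\psi\rangle-\frac i\hbar\langle u,H\psi\rangle+O(\hbar).$$
Take $\theta=iy/(T-1)$ with $|y|\le1$, and integrate over $[1,T]$. We obtain
$$|F(\theta)-1-isy|\le(1+C_2)\eta+o(1)+C_2y^2 .$$
With $\eta=\eta_0/(2+2C_2)$, this is (iv) for $\hbar$ small. We have contradicted Lemma \ref{lem-three}.
\end{proof}

\subsection{End of the proofs}\label{subsec-end}

Restrict $\hbar$ to the values with $\hbar^{-3}\in\mathbb N$ and, in the potential case, $\tau$ to the multiples of $\hbar^2$. For each $\hbar$ there are at most $\hbar^{-2}$ values of $\tau$, and $\sum\hbar^4<\infty$. By the Borel--Cantelli lemma, almost every $\omega\in\Omega_*$ belongs to only finitely many of the sets $\CB(\hbar,\tau)$. Almost surely, this holds simultaneously for all $a\in\CA$, all rational $\delta,c$, all integers $C_1,p,n$ and all $Y=O_j$. Fix such an $\omega$.

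Suppose that a semiclassical measure $\mu$, given by functions $\psi_j$, violates \eqref{eq-main}. Proposition \ref{prop-count} provides $a$ with $\mu(a)>0$. Choose a rational $c$ with $0<c<\min(1,\mu(a))$. The same proposition, with $\eps=c/5$, provides $Y,p,n$ such that $\omega\in\Omega_*$.

Replace $\psi_j$ by the normalization of $\mathbf 1_{[0,2]}(P_j)\psi_j$. This preserves the conditions of Definition \ref{def-sc} and the measure $\mu$. The new sequence is bounded in every semiclassical Sobolev space. In particular $\langle A_0\psi_j,\psi_j\rangle\to\mu(a)$, and we can fix a suitable $C_1$.

Round $\hbar_j$ and $\tau_j$ to the above discrete values, after decreasing $\delta$ to a smaller rational number in the potential case. This changes $P_j\psi_j$ by $O(\hbar_j^2)$. Then \eqref{eq-bad} holds for all large $j$, contrary to the choice of $\omega$.

Thus \eqref{eq-main} holds almost surely in both cases. The metric case is Theorem A. \qed

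\medskip
If $K$ is empty or has zero topological entropy, then $h(\mu|_K)=0$, and Ruelle's inequality turns \eqref{eq-main} into Pesin's formula. If $O=\emptyset$, then $g_\omega=g_0$ and $K=SM$, so \eqref{eq-main} reads $2h(\mu)\ge\lambda^+(\mu)$. This proves Corollary B. \qed

\section{Proofs of Theorems C and D}\label{sec-CD}

We need a known consequence of Pesin theory, and recall its proof.

\begin{lemma}\label{lem-srb}
On a closed rank one manifold of nonpositive curvature, let $\mu$ be an invariant probability with $h(\mu)=\lambda^+(\mu)$. Then $\mu|_{\Reg}$ is a multiple of $m_{\Reg}$.
\end{lemma}

\begin{proof}
By Ruelle's inequality, almost every ergodic component $\nu$ of $\mu$ satisfies Pesin's formula. Consider one with $\nu(\Reg)=1$. Its only zero exponent is in the flow direction \cite[Section 3]{BCFT}. By \cite{LY}, Pesin's formula implies that its conditional measures on unstable manifolds are absolutely continuous. By absolute continuity of the stable lamination, the points which are forward generic for $\nu$ then have positive Liouville measure \cite{PS}.

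These points lie in $\Reg$, whose complement is closed and invariant. Since $m_{\Reg}$ is ergodic \cite{P,BB}, some of them are also generic for $m_{\Reg}$. Hence $\nu=m_{\Reg}$.
\end{proof}

\noindent{\bf Proof of Theorem C.} By the Gauss--Bonnet formula, $O\ne\emptyset$. The curvature of $g_\omega$ is negative exactly on $O$, so $K$ is the set of flat geodesics and $\Reg=SM\setminus K$. Jacobi fields grow at most linearly along flat geodesics. By Ruelle's inequality, $K$ carries no measure of positive entropy. Corollary B(1) and Lemma \ref{lem-srb} give the result. \qed

\medskip
\noindent{\bf Proof of Theorem D.} Here $K=\emptyset$. The potential case of Subsection \ref{subsec-end} and Ruelle's inequality give $h(\mu)=\lambda^+(\mu)$. The last assertion follows from Lemma \ref{lem-srb}. \qed

\appendix
\section{The geodesics which avoid the perturbation}\label{app}

Suppose that the surface contains a flat cylinder $(-l,l)\times\mathbb R/L\mathbb Z$. All the metrics $g_\omega$ agree there. Take $0\ne f\in C_c^\infty(-l,l)$ and $\hbar_j=L/2\pi j$. The functions $\psi_j=f(x)e^{iy/\hbar_j}$ satisfy $(P_j-1)\psi_j=O(\hbar_j^2)$, as in \cite{Do}. After normalization, their semiclassical measure is carried by flat closed geodesics. So the value $t=0$ occurs in Theorem C, for every $\omega$.

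In the opposite direction, suppose that $2h(\nu)<\lambda^+(\nu)$ for every invariant probability $\nu$ on $K$. This is the pressure condition of \cite{NZ}. Subtracting Ruelle's inequality for $\mu|_{SM\setminus K}$ from \eqref{eq-main} gives $2h(\mu|_K)\ge\lambda^+(\mu|_K)$. Hence $\mu(K)=0$, and Pesin's formula holds almost surely, even though $K$ may have positive entropy.

We do not determine which measures $\mu_{\mathrm{flat}}$ arise from exact eigenfunctions. Nor do we prove Theorem C for any metric given in advance: for such a metric the method yields only Corollary B(2).

\begin{thebibliography}{99}
\bibitem{H} A. Hassell, Ergodic billiards that are not quantum unique ergodic, with an appendix by the author and L. Hillairet, \emph{Ann. of Math.} 171 (2010).
\end{thebibliography}

\end{document}
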